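# Good Reduction of Weighted Hypersurfaces and Monodromy at the Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Shafarevich finiteness conjecture for hypersurfaces in almost all weighted projective spaces. Suppose that no two monomials have the same degree less than or equal to the sum of the weights. Then, in any given degree and over any number field, only finitely many hypersurfaces have good reduction outside a given finite set of primes. The same holds in ordinary projective space for hypersurfaces with few monomials or with a sufficiently general diagonal symmetry. The proof combines the subspace theorem with a result on the monodromy of degenerating cyclic covers.

## 1. Introduction

Give the variables $x_1,\dots,x_N$, where $N\ge3$, positive integer weights $w_1,\dots,w_N$, and write $|w|$ for their sum. A *form* of degree $d$ is a polynomial

$$F(x)=\sum a_\alpha x^\alpha,\qquad \langle\alpha,w\rangle=d. \tag{1.1}$$

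It defines a hypersurface in the weighted projective space $\mathbb P(w)$. We call $F$ *quasi-smooth* if the origin is the only common zero of $F$ and its partial derivatives over an algebraic closure.

Let $K$ be a number field, $S$ a finite set of places containing the infinite ones, and $\mathcal O_S$ the ring of $S$-integers. A form has *good reduction outside $S$* if its coefficients lie in $\mathcal O_S$ and it is quasi-smooth modulo every prime not in $S$. Two forms are *equivalent* if they differ by a substitution $x_i\mapsto\lambda_ix_i$ with $\lambda_i\in K^*$.

The Shafarevich conjecture for hypersurfaces, formulated by Javanpeykar and Loughran [15] for ordinary projective space, predicts that there are only finitely many hypersurfaces of given degree and dimension with good reduction outside $S$. For binary forms this goes back to Birch and Merriman [3], and for curves it is Faltings' theorem [12]. In higher dimension it is known in special cases, among them:

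- quartic surfaces and cubic fourfolds [2];
- complete intersections of Hodge level at most one [15];
- sextic surfaces [16] and certain weighted surfaces [17].

These results rest on Faltings' theorem, by way of an associated curve or abelian variety. For hypersurfaces of large dimension and degree, Lawrence and Venkatesh [21] proved that the points with good reduction are not Zariski-dense in the parameter space. Their method gives finiteness when a large supply of rank one local systems is available, as for hypersurfaces in abelian varieties [20], certain hypersurfaces in tori [18], and very irregular varieties [19].

Say that the weights are *separated* if no two distinct monomials have the same degree $\le|w|$. Our main result is the following.

**1.1. Theorem.** *Suppose that the weights are separated and that $d>|w|$. For every $K$ and $S$, the forms of degree $d$ with good reduction outside $S$ fall into finitely many equivalence classes.*

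The restriction on $d$ costs nothing, since a smaller degree contains at most one monomial. For every $N$ the separated weight vectors have density one (§7). An example is $(76,77,81,101)$.

If the weights are separated, pairwise coprime and divide $d$, and $N\ge4$, then the hypersurfaces in the theorem are smooth and simply connected, with ample canonical class [9]. Their number of moduli grows like $d^{N-1}$. To our knowledge, finiteness was not previously known for all hypersurfaces of large degree in any weighted projective space of dimension three or more.

The weights $(1,\dots,1)$ are not separated, and we do not prove the conjecture for all hypersurfaces in ordinary projective space. We do obtain the following cases of it.

**1.2. Theorem.** *Let all weights be $1$ and let $d>N$. Finiteness as in Theorem 1.1 holds for*

*(a) the forms with fewer than $d/N+1$ monomials;*

*(b) the forms which are eigenvectors for a given finite diagonal group $\Lambda$, provided that distinct monomials of degree $N$ have distinct characters under $\Lambda$.*

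In (b) one can take the group generated by $x_i\mapsto\zeta^{c_i}x_i$, where $c=(0,1,N+1,\dots,(N+1)^{N-2})$ and $\zeta$ has order $q>N(N+1)^{N-2}$. When $d$ is a large multiple of $q$, the invariant hypersurfaces account for a fraction of about $1/q$ of the number of moduli.

Both theorems are instances of one statement. Put $s=|w|/d$. Call a set $\mathcal A$ of exponents of degree $d$ *admissible* if $s<1$ and $|G|^{-2s}$ is locally integrable on $(\mathbb C^*)^N$ for every nonzero complex form $G$ supported on $\mathcal A$.

**1.3. Theorem.** *If $\mathcal A$ is admissible, the forms supported on $\mathcal A$ with good reduction outside $S$ fall into finitely many equivalence classes.*

The arithmetic part of the proof follows a known pattern: one passes to an unramified cover in which the boundary has many components, and applies the subspace theorem there. This is how Corvaja and Zannier [6] proved Siegel's theorem, and the same device underlies Faltings' examples [13] and the results of [1]. Related uses of unramified covers appear in [10] and [24]. We use the subspace theorem in the form given by Ru and Vojta [25].

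Our covers come from the monodromy of the cyclic covers branched along the hypersurfaces, which Carlson and Toledo [5] used to study discriminant complements. The difficulty is that finiteness requires the boundary to split on *every* subvariety of the moduli space, and nothing is known about the monodromy group of an arbitrary subvariety. We show that the monodromy near a boundary divisor is always smaller than the global monodromy, without determining either group. If the two were equal, the Grothendieck residue of $F$ would stay bounded as $F$ became singular, which is impossible.

## 2. Outline of the proof

Fix an admissible set $\mathcal A$ and put $m=N-1$. Let $U$ be the variety of quasi-smooth forms supported on $\mathcal A$, which we may suppose nonempty. The torus $T=\mathbb G_m^N$ acts on $U$ by substitution. In §3 we show that $U$ is affine and that the stabilizers are finite. Hence all orbits are closed, and they are the points of an affine variety $M=U/T$.

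To each nonzero form attach the smooth affine variety

$$Y_F=\{F=1\}\subset\mathbb A^N. \tag{2.1}$$

This is the affine part of the $d$-fold cyclic cover of $\mathbb P(w)$ branched along $F=0$. For $F\in U$ it is the Milnor fiber of an isolated singularity. The groups $H^m_c(Y_F,\mathbb Z)$ are free and form a $T$-equivariant local system on $U$.

Let $X$ be a smooth connected complex variety, $E\subset X$ a smooth irreducible divisor, and $X-E\to U$ a morphism. Write $\Gamma$ for the monodromy group of the local system on $X-E$. Write $\Gamma_E\subset\Gamma$ for its monodromy group on a punctured tubular neighborhood of $E$. The main geometric step, carried out in §5, is the following.

**2.1. Theorem.** *Suppose that some regular function on $M$ acquires a pole along $E$. Then the Zariski closure of $\Gamma_E$ has smaller dimension than that of $\Gamma$.*

The arithmetic step is proved in §6. A set of points of an affine variety over $\overline{\mathbb Q}$ is called *integral* if, in some closed embedding, all their coordinates lie in a single ring $\mathcal O_S$. By the theorems of Chevalley–Weil and Hermite, the preimage of an integral set under a finite étale map is integral.

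**2.2. Criterion.** *Let $Z$ be an irreducible affine variety of positive dimension over $\overline{\mathbb Q}$, with a tower of finite étale Galois covers $Z_k\to Z$, not necessarily connected. Let $\mathcal G$ be the image of the absolute Galois group of $\overline{\mathbb Q}(Z)$ in the inverse limit of the covering groups. Suppose that whenever a regular function on $Z$ has a pole along a prime divisor $E$ of a smooth birational model, the decomposition group of $E$ has infinite index in $\mathcal G$. Then no integral set is Zariski-dense in $Z$.*

Granting these, we prove Theorem 1.3.

The quasi-smooth forms make up an open subscheme of $\mathbb A^{\mathcal A}_{\mathbb Z}$ with generic fiber $U$. The forms with good reduction are its $\mathcal O_S$-points, so they form an integral set in $U$.

Let $U_k\to U$ be the finite étale cover which parametrizes bases of $H^m_c(Y_F,\mathbb Z/3^k)$. It is defined over $\mathbb Q$ by étale cohomology, and $T$ acts on it. Put $M_k=U_k/T$.

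An element of $T$ which fixes a point of $U_1$ acts on $H_c^m(Y_F,\mathbb Z)$ with finite order and trivially modulo $3$. It therefore acts trivially, by Minkowski's lemma. It follows that the covering group of $U_k\to U_1$ acts freely on $M_k$. Thus $M_k\to M_1$ is finite étale and Galois, and its pullback to $U_1$ is $U_k$. The map $M_1\to M$ is finite.

Lift the forms with good reduction to $U_1$ and project them to $M_1$. The result is an integral set. Suppose that it is infinite, and let $Z$ be a positive-dimensional component of its Zariski closure.

Let $E$ be a divisor as in the criterion. Since $M_1$ is finite over $M$, some regular function on $M$ has a pole along $E$. After a finite extension of the function field, the generic point of $Z$ lifts to $U_1$, and we are in the situation of Theorem 2.1.

Up to finite index, $\mathcal G$ and the decomposition group are the $3$-adic closures of $\Gamma$ and $\Gamma_E$. If the second had finite index in the first, a subgroup of finite index in $\Gamma$ would lie in the Zariski closure of $\Gamma_E$. Theorem 2.1 forbids this. The criterion therefore applies to $Z$ and gives a contradiction. So the forms with good reduction lie in finitely many $T$-orbits.

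It remains to count equivalence classes in the orbit of one such form $F$. This orbit is closed in $U$, and the coefficients $a_\alpha$ with $\alpha$ in the support of $F$ are invertible on it. After enlarging $S$, these coefficients are therefore $S$-units for every form $F'$ with good reduction in the orbit.

The ratios $a_\alpha(F')/a_\alpha(F)$ define a homomorphism to $\mathcal O_S^*$ from the lattice spanned by the support, and this homomorphism determines $F'$. The lattice has finite index in $\mathbb Z^N$, and $\mathcal O_S^*$ is finitely generated. Hence the homomorphisms which extend to $\mathbb Z^N$ have finite index among all homomorphisms. Two forms in the same coset are equivalent, which completes the proof.

Theorems 1.1 and 1.2 are deduced from Theorem 1.3 in §7.

## 3. Residues and the discriminant

In §§3–5 we work over $\mathbb C$. Let $F_1,\dots,F_N$ be the partial derivatives of $F$ and let $J_F$ be the ideal they generate. By Euler's formula, $F$ is quasi-smooth if and only if the $F_i$ have no common zero except the origin.

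Put $\sigma=Nd-2|w|$ and let $P_\sigma$ be the space of all forms of degree $\sigma$. Using divided differences, write

$$F_i(x)-F_i(y)=\sum_j b_{ij}(x,y)(x_j-y_j),\qquad D_F(x,y)=\det(b_{ij}). \tag{3.1}$$

The polynomial $D_F$ is homogeneous of degree $\sigma$ in $(x,y)$, and it depends polynomially on $F$.

For $F\in U$ the Jacobian ring has a one-dimensional socle in degree $\sigma$, spanned by $D_F(0,y)$. The *Grothendieck residue* is the linear function $\operatorname{Res}_F$ on $P_\sigma$ which vanishes on $J_F\cap P_\sigma$ and takes the value $1$ on $D_F(0,y)$. It depends holomorphically on $F\in U$.

**3.1. Lemma.** *Suppose that a sequence of forms in $U$ converges to $F$ and that their residues are bounded. Then $F\in U$.*

**Proof.** Passing to a subsequence, we obtain a linear function on $P_\sigma$ which vanishes on $J_F\cap P_\sigma$ and takes the value $1$ on $D_F(0,y)$.

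Suppose that the $F_i$ have a common zero $v$ with some $v_j\ne0$. Set $x=v$ in (3.1). Cramer's rule gives

$$(v_j-y_j)\,D_F(v,y)\in J_F .$$

The element $v_j-y_j$ has a nonzero constant term, so it is not a zero divisor in the graded ring $\mathbb C[y]/J_F$. Hence $D_F(v,y)\in J_F$. The component of degree $\sigma$ of this polynomial in $y$ is $D_F(0,y)$, which therefore lies in $J_F$. This is a contradiction. ∎

**3.2. Corollary.** *The variety $U$ is affine, and $T$ acts on it with finite stabilizers.*

**Proof.** Suppose that the complement of $U$ in $\mathbb A^{\mathcal A}$ has a component of codimension at least two. By Hartogs' theorem the residue extends across a general point of this component, contrary to the lemma. So $U$ is the complement of a hypersurface.

An infinite stabilizer gives a nontrivial relation $\sum\rho_ix_iF_i=0$ with constant $\rho_i$. Since the $F_i$ form a regular sequence, $\rho_ix_i$ lies in the ideal generated by the $F_j$ with $j\neq i$. These have degrees $d-w_j>w_i$, so every $\rho_i$ is zero, a contradiction. ∎

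We now recall how the residue enters the Hodge theory of $Y_F$. The variety $Y_F$ carries the volume form

$$\omega_F=dx_1\wedge\dots\wedge dx_N/dF .$$

The group of $d$-th roots of unity acts on $Y_F$ by $x_i\mapsto\zeta^{w_i}x_i$. The form $\omega_F$ belongs to the character $\chi(\zeta)=\zeta^{|w|}$, which is nontrivial because $0<s<1$.

For $F\in U$, let $H$ be the sum of the nontrivial eigenspaces of $H^m(Y_F,\mathbb C)$, and write $\mathrm{Fil}$ for the Hodge filtration. We need two known facts.

**3.3. Theorem (Steenbrink [27]).** *The natural map identifies $H$ with the corresponding part of $H^m_c(Y_F,\mathbb C)$. These spaces form a polarized variation of Hodge structure of weight $m$ on $U$. The space $\mathrm{Fil}^mH_\chi$ is a line, spanned by the class of $\omega_F$.*

**3.4. Theorem (Varchenko [29]; see also [14, Theorem 10.28]).** *There is a constant $\kappa\ne0$, depending only on $w$ and $d$, such that the cup product on $H$ satisfies*

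$$\langle\omega_F,\,B\omega_F\rangle=\kappa\operatorname{Res}_F(B)\qquad(F\in U,\ B\in P_\sigma).$$

The second is the weighted homogeneous case of the identification of the residue pairing with the leading term of the intersection pairing. For ordinary projective hypersurfaces the corresponding formula is due to Carlson and Griffiths [4].

## 4. Bounds on the volume form

For any nonzero form $F$ supported on $\mathcal A$, define

$$I(F)=\int_{Y_F}|\omega_F|^2,\qquad h_F(u)=s\max_\alpha\bigl(\langle\alpha,u\rangle+\log|a_\alpha|\bigr)-\sum_i u_i ,$$

where $u\in\mathbb R^N$. The function $h_F$ is unchanged when a multiple of $w$ is added to $u$. Admissibility is used only in the next lemma, which says that the size of $I(F)$ is determined by the absolute values of the coefficients.

**4.1. Lemma.** *Up to positive constant factors which are independent of $F$, the integral $I(F)$ is bounded above and below by*

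$$\sum_{u\in\mathbb Z^{m}\times\{0\}}e^{-2h_F(u)}. \tag{4.1}$$

**Proof.** Let $\lambda$ be Lebesgue measure on $\mathbb C^N$. The measure $|F|^{-2s}d\lambda$ is invariant under the scaling $x_i\mapsto r^{w_i}x_i$ for $r>0$. Integration over the fibers of $F$ shows that its mass on $\{1\le|F|\le e\}$ is a constant multiple of $I(F)$. By scale invariance, the same is true of its mass on $\{1\le|x_N|\le e\}$.

Up to a null set, the latter region is the union of the sets

$$B_u=\{e^{u_i}\le|x_i|\le e^{u_i+1}\text{ for all }i\},\qquad u\in\mathbb Z^m\times\{0\}.$$

By admissibility, every nonzero $G$ supported on $\mathcal A$ has log canonical threshold greater than $s$ along the compact set $B_0$. Demailly and Kollár [8, Main Theorem 0.2] proved that in this situation $|G'|^{-2s}\to|G|^{-2s}$ in $L^1(B_0)$ as $G'\to G$. Thus $\int_{B_0}|G|^{-2s}d\lambda$ is a continuous positive function of $G\neq0$. By homogeneity it is comparable to $\|G\|^{-2s}$, where $\|G\|$ is the largest absolute value of a coefficient.

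Apply this to $G(x)=F(e^{u_1}x_1,\dots,e^{u_N}x_N)$. We find that the mass of $B_u$ is comparable to $e^{-2h_F(u)}$. ∎

If $F\in U$, then $I(F)$ is finite. Indeed, $|F|^{-2s}$ is locally integrable away from the origin, and the scaling has a compact fundamental domain there. So (4.1) converges. Consequently there is a $c>0$ such that

$$s\max_{\alpha\in\operatorname{supp}F}\langle\alpha,u\rangle-\sum_iu_i\ \ge\ c\,|u|\qquad\text{when }u_N=0. \tag{4.2}$$

For otherwise $h_F$ would be bounded above near a ray, and hence at infinitely many lattice points. In particular, the left side of (4.2) is nonnegative on all of $\mathbb R^N$.

**4.2. Lemma.** *Let $F_t$ be a holomorphic family of forms on a disk, with $F_t\in U$ for $t\ne0$. Suppose that $(1,\dots,1)$ is a nonnegative linear combination of the exponents occurring in $F_0$. Then $I(F_t)=O\bigl(\,\bigl|\log|t|\bigr|^m\bigr)$ as $t\to0$.*

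**Proof.** Pairing with $w$ shows that the coefficients of the linear combination add up to $s$. The coefficients of $F_t$ belonging to these exponents stay bounded away from zero. Hence $h_{F_t}\ge-C$ for some constant $C$, and the terms of (4.1) are uniformly bounded.

For small $t\neq0$ the support of $F_t$ is constant, and its nonzero coefficients are bounded below by a power of $|t|$. By (4.2),

$$h_{F_t}(u)\ge c|u|-C\bigl|\log|t|\bigr|\qquad(u_N=0).$$

So the terms with $|u|>(2C/c)\bigl|\log|t|\bigr|$ have bounded sum. The number of remaining terms is $O(|\log|t||^m)$. ∎

Finiteness of such an integral has the following standard consequence.

**4.3. Lemma.** *Let $\eta$ be a square-integrable algebraic $m$-form on a smooth variety $Y$ of pure dimension $m$. Then its class is the image of an element $\gamma\in\mathrm{Fil}^mH^m_c(Y)$ with $\langle\gamma,\bar\gamma\rangle=\int_Y\eta\wedge\bar\eta$.*

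**Proof.** The form extends holomorphically to a smooth compactification $\bar Y$. Its class restricts to zero on $\bar Y-Y$, because $\mathrm{Fil}^mH^m$ vanishes for a projective variety of dimension less than $m$. By strictness, the class comes from some $\gamma\in\mathrm{Fil}^mH_c^m(Y)$. The cup product can be computed on $\bar Y$. ∎

In particular, for $F\in U$ the square of the Hodge norm of $\omega_F$ is a constant multiple of $I(F)$.

## 5. Monodromy along a boundary divisor

We prove Theorem 2.1. Suppose, to the contrary, that the Zariski closures of $\Gamma$ and $\Gamma_E$ have the same dimension.

We may shrink $X$ to any Zariski-open set which meets $E$. We may also pass to a finite extension of the function field and a divisor above $E$, since this replaces both groups by subgroups of finite index. We can therefore assume the following:

1. $X$ is affine, and $E$ is the divisor of a regular function $t$.
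2. The Zariski closure of $\Gamma$ is connected, so that $\Gamma_E$ is Zariski-dense in it.
3. The monodromy $\tau$ of a small loop around $E$ is unipotent on $H$.

By (2), every subspace which is invariant under $\Gamma_E$ is invariant under $\Gamma$.

**Choice of equation.** Let $\nu_\alpha$ be the order of $a_\alpha$ along $E$, for those $\alpha$ with $a_\alpha\not\equiv0$. Minimize $\sum\rho_i$ on the nonempty polyhedron

$$\{\rho\in\mathbb R^N:\ \nu_\alpha+\langle\alpha,\rho\rangle\ge0\text{ for all }\alpha\}.$$

Applying the remark after (4.2) to $-\rho$ gives $\sum\rho_i\ge s\min_\alpha\langle\alpha,\rho\rangle\geq -s\max_\alpha\nu_\alpha$. So the minimum exists, and it is attained at a rational point. By Farkas' lemma, $(1,\dots,1)$ is a nonnegative combination of those $\alpha$ for which equality holds at this point.

After extracting a root of $t$, we may suppose that $\rho$ is integral. Replace $F(x)$ by $F(t^{\rho_1}x_1,\dots,t^{\rho_N}x_N)$. This changes neither the local system nor the map to $M$.

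The coefficients of $F$ are now regular on $X$. After shrinking $X$, for every $e\in E$ the vector $(1,\dots,1)$ is a nonnegative combination of exponents occurring in $F_e$. Moreover

$$F_e\notin U\qquad\text{for all }e\in E, \tag{5.1}$$

because some regular function on $M$ has a pole along $E$.

**Two invariant subspaces.** The varieties (2.1) now form a smooth family $f$ over all of $X$. Shrinking again, we may assume that the constructible sheaf $R^mf_!\mathbb C$ is locally constant on $E$.

Fix $e\in E$ and a small disk $\Delta$ through $e$, lying on an algebraic curve transverse to $E$, with coordinate $t$. Write $F_t$, $Y_t$, $\omega_t$ for the objects over $\Delta$. Transporting compactly supported classes from $Y_0$ into a nearby fiber defines a map

$$g:H^m_c(Y_0,\mathbb C)\longrightarrow H^m_c(Y_t,\mathbb C).$$

It commutes with the covering group and preserves cup products. As $e$ varies, these maps form a morphism of local systems on the punctured tubular neighborhood of $E$. Hence the subspace

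$$W=g\bigl(H^m_c(Y_0,\mathbb C)_\chi\bigr)\subset H_\chi$$

is invariant under $\Gamma_E$, and therefore under $\Gamma$.

The second subspace comes from a theorem of Deligne [7, 1.12–1.13]. It states that a polarized complex variation of Hodge structure on a smooth quasi-projective variety is a direct sum $\bigoplus V_i\otimes M_i$, where the $V_i$ are variations with irreducible monodromy and the $M_i$ are constant Hodge structures.

Apply this to $H_\chi$ on $X-E$. The top step $\mathrm{Fil}^mH_\chi$ has rank one. So it lies in a single summand, where it is the tensor product of the top step of $V_i$ with a fixed line in $M_i$. Thus there is an *irreducible* local subsystem $V\subset H_\chi$ which contains the class of $\omega_F$ at every point. We will show that $V\subset W$.

**The limit.** The transformation $\tau$ is central in $\Gamma_E$, hence central in $\Gamma$. By Deligne's theorem $H$ is a semisimple $\Gamma$-module, and by Schur's lemma $\tau$ acts by a scalar on each irreducible summand. Being unipotent, $\tau$ acts trivially on $H$.

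So we may regard $H$ as a fixed vector space over the punctured disk. The polarized variation of Hodge structure extends across $t=0$ [26, §4]. Write $\mathrm{Fil}_0$ for the filtration at the origin. By continuity, the line $\mathrm{Fil}_0^mH_\chi$ lies in $V$.

The Hodge norms are uniformly comparable to a fixed norm on $H$ near $t=0$. By Lemmas 4.2 and 4.3, the holomorphic function $t\mapsto[\omega_t]\in H$ grows at most like a power of $|\log|t||$. Its singularity is therefore removable, and

$$[\omega_t]\text{ is bounded as }t\to0. \tag{5.2}$$

Consequently $I(F_t)$ is bounded. By Fatou's lemma $I(F_0)$ is finite. Lemma 4.3, followed by projection to the $\chi$-eigenspace, gives a class

$$\gamma\in\mathrm{Fil}^mH^m_c(Y_0)_\chi,\qquad\langle\gamma,\bar\gamma\rangle\ne0 .$$

Since $g$ preserves cup products, $g(\gamma)$ is a nonzero element of $W$.

Let $r:H\to H^m(Y_0)$ be the transpose of $g$. It satisfies

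$$r(\mathrm{Fil}^p_0)\subset\mathrm{Fil}^pH^m(Y_0). \tag{5.3}$$

This is the usual compatibility of the limit Hodge filtration with restriction to the special fiber. To see it, make a base change and embed the family as an open set in a projective semistable family, in which the boundary and the special fiber together form a normal crossing divisor. The limit filtration is then computed by the truncations of the relative logarithmic de Rham complex [28, §5]. Restriction maps this filtered complex to the logarithmic de Rham complex of the closure of $Y_0$, which computes the Hodge filtration of $Y_0$.

The spaces $\mathrm{Fil}^mH^m_c(Y_0)$ and $\mathrm{Fil}^1H^m(Y_0)$ pair to zero. By (5.3), $g(\gamma)$ is therefore orthogonal to $\mathrm{Fil}^1_0$. Since the limit is a polarized Hodge structure of weight $m$, this means that

$$g(\gamma)\in\mathrm{Fil}^m_0H_\chi\subset V .$$

Thus $V\cap W\ne0$. Both subspaces are $\Gamma$-invariant and $V$ is irreducible, so $V\subset W$.

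**The contradiction.** Choose classes $\gamma_j\in H_c^m(Y_0)_\chi$ whose images form a basis of $W$. Since $[\omega_t]\in V\subset W$, we can write

$$[\omega_t]=\sum_jc_j(t)\,g(\gamma_j).$$

The functions $c_j$ are bounded, by (5.2).

The Poincaré dual of $\gamma_j$ is a compact cycle in $Y_0$. It moves in a smooth family of compact cycles $C_j(t)\subset Y_t$, dual to $g(\gamma_j)$. By Theorem 3.4, for every $B\in P_\sigma$,

$$\kappa\operatorname{Res}_{F_t}(B)=\pm\sum_jc_j(t)\int_{C_j(t)}B\,\omega_t .$$

The integrals are continuous at $t=0$. So the residues are bounded, and Lemma 3.1 gives $F_0\in U$. This contradicts (5.1), and Theorem 2.1 is proved. ∎

## 6. Non-density of integral points

We now prove Criterion 2.2. For a big divisor $L$ and a nonzero effective Cartier divisor $D$ on a projective variety, put

$$\beta(L,D)=\liminf_{\nu\to\infty}\frac{\sum_{i\ge1}h^0(\nu L-iD)}{\nu\,h^0(\nu L)} .$$

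Write $h_L$ for a height and $m_S(\cdot,D)$ for the sum over $S$ of local Weil functions of $D$. Divisors *intersect properly* if, at each point, the local equations of those passing through it form a regular sequence.

**6.1. Theorem (Ru–Vojta [25, General Theorem]).** *Let $D_1,\dots,D_q$ be nonzero effective Cartier divisors which intersect properly on a projective variety over a number field. Let $L$ be big, and suppose that $\beta(L,D_j)\ge b$ for all $j$. Then for every finite $S$ and every $\epsilon>0$,*

$$b\sum_jm_S(x,D_j)\le(1+\epsilon)h_L(x)+O(1)$$

*for all rational points outside a proper Zariski-closed set.*

Let $n=\dim Z$. Embed $Z$ in affine space and resolve its projective closure. We obtain a smooth projective variety $X$ on which the pullback $L$ of the hyperplane at infinity is supported on a simple normal crossing divisor $D$. The divisor $L$ is nef and big, and $L\le aD$ for some positive integer $a$. An integral set satisfies

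$$h_L(x)=m_S(x,L)+O(1)\le a\,m_S(x,D)+O(1) \tag{6.1}$$

on the open set where $X$ and $Z$ agree.

Let $\pi:X_k\to X$ be the normalization of $X$ in the function field of a component of $Z_k$. It is a Galois cover, of degree $\delta$ say, which is étale outside $D$. Locally it is a quotient of a Kummer cover. Hence $X_k$ is Cohen–Macaulay, and the irreducible components over any one component $E$ of $D$ are disjoint.

We can therefore write

$$\pi^*E=E_1+\dots+E_q ,$$

where the $E_j$ are disjoint Cartier divisors with irreducible support, permuted transitively by the Galois group. Taken over all $E$, these divisors intersect properly. The number $q$ is the index of the decomposition group of $E$ in the Galois group of $\pi$. By hypothesis it tends to infinity with $k$.

**6.2. Lemma.** *For any positive integer $c$, if $k$ is large then $\beta(\pi^*L,E_j)\ge c/2$ for all $E$ and $j$.*

**Proof.** Choose an ample divisor $A$ on $X$ such that $A$, $A-L$ and $A+E$ are base point free. For $0\le i\le c\nu$, the difference between $(1+c)\nu A$ and $\nu L-iE$ is then base point free. Also $\mathcal O(E_j)$ and $\pi^*\mathcal O(E)$ agree on $E_j$. Hence

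$$h^0\bigl(E_j,\ \nu\pi^*L-iE_j\bigr)\le h^0\bigl(E_j,\ (1+c)\nu\,\pi^*A\bigr).$$

As $\nu\to\infty$, the right side is asymptotic to

$$\frac{\bigl((1+c)\nu\bigr)^{n-1}}{(n-1)!}\cdot\frac{\delta\,(A^{n-1}\cdot E)}{q}.$$

On the other hand, $h^0(\nu\pi^*L)$ is asymptotic to $\nu^n\delta L^n/n!$. Subtract $E_j$ from $\nu\pi^*L$ one copy at a time, at most $c\nu$ times. The proportion of sections lost is at most

$$\frac{n\,c\,(1+c)^{n-1}(A^{n-1}\cdot E)}{q\,L^n}+o(1).$$

When $q$ is large, this is less than $1/2$ for all large $\nu$. Then the first $c\nu$ terms of the sum defining $\beta$ are each at least $h^0(\nu\pi^*L)/2$. ∎

Take $c=8a$ and fix $k$ as in the lemma. Suppose that $Z$ has a dense integral set. It lifts to a dense set of points of $X_k$, all defined over one number field. Enlarge this field so that all the divisors above are defined over it.

Theorem 6.1 with $\epsilon=1$, combined with (6.1), gives

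$$4h_L(x)\le4a\,m_S(x,D)+O(1)\le2h_L(x)+O(1)$$

on a dense subset. The height is therefore bounded on that subset, which is finite by Northcott's theorem. This is impossible since $n>0$, and the criterion is proved. ∎

## 7. Admissible sets of monomials

It remains to verify admissibility in the situations of Theorems 1.1 and 1.2. The first argument uses multiplier ideals to produce equations of low degree for the very singular points of a hypersurface, in the manner of Esnault and Viehweg [11].

**7.1. Lemma.** *Let $d>|w|$. If the weights are separated, the set of all exponents of degree $d$ is admissible. In the situation of Theorem 1.2(b), the set of exponents of degree $d$ with any given character is admissible.*

**Proof.** Let $G$ be a nonzero form of the kind considered. Substitute $x_i=z_i^{w_i}$, which is a local isomorphism on the torus. This turns $G$ into the equation of a divisor $D$ of degree $d$ in $\mathbb P^{N-1}$.

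Let $\mathcal J$ be the multiplier ideal of $sD$, a divisor of degree $|w|$. Nadel's vanishing theorem [22, §9.4] gives

$$H^i(\mathcal J(k))=0\qquad\text{for }i>0,\ k>|w|-N.$$

By Castelnuovo–Mumford regularity, $\mathcal J(|w|)$ is generated by its global sections.

In the first case, the space of these sections is invariant under the group $\prod\mu_{w_i}$ acting on the $z_i$. Two monomials of degree $|w|$ in $z$ with the same character can be written as $z^\beta x^\alpha$ and $z^\beta x^{\alpha'}$. Here $x^\alpha$ and $x^{\alpha'}$ have the same weighted degree $\le|w|$, so they are equal. Thus distinct monomials have distinct characters.

In the second case, the space of sections is invariant under $\Lambda$, and distinct monomials have distinct characters by hypothesis.

In both cases the space of sections is spanned by monomials. So $\mathcal J$ is trivial on the torus, which means that $|G|^{-2s}$ is locally integrable there. ∎

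**7.2. Lemma.** *A set of $k$ exponents is admissible if $s<1$ and $s(k-1)<1$.*

**Proof.** We recall the argument of Hajós' lemma. Restrict a nonzero form $G$ to a curve $x_i=p_ie^{c_iz}$ through a point $p$ of the torus, with $c$ general. The result is a nonzero sum of at most $k$ distinct exponentials in $z$. By the Vandermonde determinant it vanishes to order at most $k-1$ at $z=0$.

So $G$ has multiplicity at most $k-1$ at $p$. The log canonical threshold is at least the reciprocal of the multiplicity [22, §9.5], and hence exceeds $s$. ∎

Theorem 1.1 follows from Lemma 7.1 and Theorem 1.3. So does Theorem 1.2(b), since $\Lambda$ has finitely many characters. Theorem 1.2(a) follows from Lemma 7.2, since there are finitely many possible supports.

**Density of separated weights.** Consider the weight vectors in $[1,R]^N$. As $R\to\infty$, all but a proportion of at most $N\epsilon$ have every $w_i\ge\epsilon R$. For these, a monomial of degree $\le|w|$ has at most $N/\epsilon$ factors. Failure of separation then places $w$ on one of finitely many hyperplanes, which depend only on $N$ and $\epsilon$. So the separated vectors have density one.

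For $w=(76,77,81,101)$, a monomial of degree $\le335$ has $j\le4$ factors. Its degree is

$$76j+\alpha_2+5\alpha_3+25\alpha_4\in[76j,\,101j].$$

These intervals are disjoint, so the degree determines $j$. Expansion in base five then determines $\alpha$.

## 8. Remarks and open questions

We comment on (A) the meaning of good reduction, (B) the obstacle in ordinary projective space, and (C) two questions.

**(A) Good reduction.** It is enough to assume good reduction one prime at a time. Suppose that for each prime outside $S$ some equation $cF(\lambda_1x_1,\dots,\lambda_Nx_N)$ has good reduction at that prime. Enlarge $S$ so that $\mathcal O_S$ is principal. Then $c$ and the $\lambda_i$ can be chosen globally with the required valuations, and the theorems apply.

In Theorem 1.2(b) one may even allow arbitrary linear changes of coordinates at each prime. Enlarge $K$ so that $\Lambda$ is defined over it, and let $S$ contain the primes dividing its order. A smooth model with ample canonical class is unique [23], so $\Lambda$ preserves the lattice of linear forms of such a model. The variables have distinct characters, so this lattice is spanned by multiples of the $x_i$. Thus 1.2(b) is the conjecture of [15], as stated there, for hypersurfaces with this symmetry.

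**(B) Ordinary projective space.** Let $Q$ be a nondegenerate quadratic form and let $d$ be even. Smooth forms can degenerate to $F_0=Q^{d/2}$. Here $|F_0|^{-2s}=|Q|^{-N}$ is not locally integrable. Since $F_0$ is semistable, the degeneration cannot be removed by a change of coordinates.

In such a family the volume form concentrates near the quadric, and the class $\gamma$ of §5 is not available on $Y_0$. The natural limit lies instead in a singular degeneration of projective space, where we have no analogue of Lemma 3.1. Separation of the weights is what excludes these degenerations.

**(C) Questions.** Does Theorem 2.1 hold for the full family of smooth hypersurfaces in $\mathbb P^{N-1}$, with $GL_N$ in place of $T$? The moduli space is affine, so Criterion 2.2 would then give the conjecture in general. The question is open even for quintic surfaces.

Our proof is ineffective, because the subspace theorem is. It is natural to ask whether quantitative versions of that theorem give a bound for the number of classes in Theorem 1.1 which depends only on $w$, $d$, $K$ and the cardinality of $S$.
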